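\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\lev}{lev}
\newcommand{\sconn}{\mathrm{sc}}
\newcommand{\alg}[1]{{\boldsymbol{#1}}}
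\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\adeles}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Counting covers]{Counting covers: The metaplectic kernel of a reductive group.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Automorphic forms on covering groups live on central extensions of an adelic group $\alg{G}(\adeles)$ which split over the rational points. Deligne, and Brylinski and Deligne, construct such extensions algebraically. For simply-connected groups, the computation of the metaplectic kernel shows that there are no others.

We extend this computation to connected reductive groups over a number field. We consider all extensions by the circle in which distinct places commute. Modulo those which come from linear groups, they form a finite group, and under weak approximation we compute this group from the root datum. (A few anisotropic types require a standard hypothesis.) For split groups, every cover comes from $\alg{K}_2$ after passing to a $z$-extension. For nonsplit groups there are new covers. The starting point is a theorem that every bimultiplicative reciprocity law on tori is given by Hilbert symbols at the unramified places.
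\end{abstract}
\maketitle

\section*{Preliminaries}
\subsection{Introduction}
Let $F$ be a number field, with ring of adeles $\adeles$ and absolute Galois group $\Gamma$. Let $\alg{G}$ be a connected reductive group over $F$, and let $I = \RR/\ZZ$. By a {\em metaplectic cover} of $\alg{G}$ we mean a central extension of locally compact groups
$$1 \rightarrow I \rightarrow \tilde G \rightarrow \alg{G}(\adeles) \rightarrow 1$$
which splits over $\alg{G}(F)$, and in which the preimages of $\alg{G}(F_v)$ and $\alg{G}(F_w)$ commute for $v \neq w$. The first condition is needed to define automorphic forms, and the second to factor representations into local components. A cover of finite degree gives a metaplectic cover, by pushing out along the character used to define genuine representations. The isomorphism classes of metaplectic covers form a group $\Met(\alg{G})$ under the Baer sum.

Earlier work falls into two parts.
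\begin{enumerate}
\item
For simply-connected $\alg{G}$, the group $\Met(\alg{G})$ is the {\em metaplectic kernel}. Its computation is due to Moore \cite{Moo} and Matsumoto \cite{Mat} for split groups, to Deodhar \cite{Deo} for quasisplit groups, to Prasad and Raghunathan \cite{PRag} for isotropic groups, and to Prasad and Rapinchuk \cite{PR1} in general. It rests on Moore's theorem that Hilbert's product formula is the only relation among Hilbert symbols.
\item
For reductive $\alg{G}$ there are constructions. Brylinski and Deligne \cite{B-D} use central extensions by $\alg{K}_2$. Deligne \cite{Del} uses the \'etale cohomology of $B\alg{G}$ in degree four, and Zhao \cite{Zha} has developed this into a theory which also contains the covers of Kaletha \cite{Kal}.
\end{enumerate}

Weissman \cite{Wei} argues for working with the Brylinski--Deligne class, although it is narrower than the class of topological extensions, in part because it has a combinatorial classification. The Langlands program for covering groups has been built on these algebraic classes (see \cite{GGW}, \cite{Zha}). One would like to know what has been left out.
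\begin{question}
\label{Q1}
What is $\Met(\alg{G})$? Does every metaplectic cover have an algebraic origin?
\end{question}

The methods of (1) do not reach this question. They first classify the local extensions, and there the Steinberg relation forces Hilbert symbols to appear. For a torus no such relation is available: every continuous alternating pairing is a candidate for the commutator, and most have nothing to do with Hilbert symbols. Any rigidity must come from the product formula alone. So we are led to ask:
\begin{question}
\label{Q2}
Which families of bimultiplicative pairings $F_v^\times \times F_v^\times \rightarrow I$ satisfy a product formula? What if $F_v^\times$ is replaced by the points of a torus?
\end{question}
Theorem \ref{Reciprocity} answers Question \ref{Q2}. For the multiplicative group, the only such families are the powers of Hilbert's.

To state our answer to Question \ref{Q1}, let $(X,\Phi,Y,\Phi^\vee)$ be the based root datum of $\alg{G}$, with its action of $\Gamma$ and its Weyl group $W$. Let $X_{\sconn}$ be the character lattice for the simply-connected cover $\alg{G}_{\sconn}$ of the derived group. Put $\Lambda = \QQ/\ZZ(-1)$. A {\em level} is a pair $(q,B)$, where $q \in \Sym^2(X_{\sconn})^W \otimes \Lambda$ and $B: Y \times Y \rightarrow \Lambda$ is a symmetric bilinear form, such that
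\begin{equation}
\label{Strict}
B(\alpha^\vee, y) = \langle \alpha, y \rangle \, q(\alpha^\vee) \mbox{ for all } \alpha \in \Phi,\ y \in Y.
\end{equation}
It is {\em even} if $B(y,y) \in 2 \Lambda^\gamma$ for every $\gamma \in \Gamma$ and every $y \in Y^\gamma$. The $\Gamma$-invariant even levels form a finite group $\Lev(\alg{G})$.

We also fix a coflasque resolution (Proposition 4.1 of \cite{C-T}), which is a central extension
\begin{equation}
\label{Resolution}
1 \rightarrow \alg{P} \rightarrow \alg{G}' \rightarrow \alg{G} \rightarrow 1
\end{equation}
in which $\alg{P}$ is a quasitrivial torus, the derived group of $\alg{G}'$ is simply-connected, and the abelianization of $\alg{G}'$ is a coflasque torus. A cover is {\em linear} if its pullback to $\alg{G}'(\adeles)$ is trivial. The genuine representations of a linear cover are just the representations of $\alg{G}'(\adeles)$ on which $\alg{P}(\adeles)$ acts by a fixed character. Write $\Lin(\alg{G}) \subset \Met(\alg{G})$ for the linear covers.

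\begin{theorem}
\label{Main}
Let $\alg{G}$ be a connected reductive group over $F$. If $\alg{G}_{\sconn}$ has an anisotropic factor of type ${}^2\mathsf{A}_n$, ${}^{3,6}\mathsf{D}_4$ or $\mathsf{E}_6$, assume Hypothesis \ref{Hyp} for that factor.
\begin{enumerate}
\item
Every metaplectic cover of $\alg{G}$ has a unique level $(q,B) \in \Lev(\alg{G})$ with the following properties. Its pullback to $\alg{G}_{\sconn}(\adeles)$ is Deligne's cover attached to $q$. For every maximal $F$-torus $\alg{T}$ and almost every $v$, its commutator on $\alg{T}(F_v)$ is the Hilbert pairing attached to $B$.
\item
The resulting homomorphism
$$\lev: \Met(\alg{G}) / \Lin(\alg{G}) \rightarrow \Lev(\alg{G})$$
has finite kernel, and its image contains $2\Lev(\alg{G})$.
\item
If $\alg{G}$ satisfies weak approximation, then $\lev$ is an isomorphism.
\end{enumerate}
\end{theorem}

Weak approximation holds, for example, when $\alg{G}$ is split, simply-connected, adjoint, or absolutely almost simple \cite{San}. We note three consequences of the theorem and its proof.
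\begin{enumerate}
\item
Modulo linear covers, a reductive group has only finitely many metaplectic covers. In particular they all have finite order, although we do not assume this.
\item
If $\alg{G}$ is split with simply-connected derived group, then {\em every} metaplectic cover is a Brylinski--Deligne cover (Corollary \ref{Split}). For these groups, which include $\alg{GL}_r$ and $\alg{GSp}_{2r}$, the restriction made in \cite{Wei} loses nothing globally.
\item
In general the known constructions do not give all covers. They require a Galois-invariant quadratic refinement of $B$, whereas it suffices to have one at each place separately. Example \ref{Quaternion} is a cover of a four-dimensional torus over $\QQ$ which comes neither from $\alg{K}_2$ nor from $H^4(B\alg{G})$.
\end{enumerate}
Without weak approximation $\lev$ can fail to be injective (Example \ref{NoWA}), and in that case we do not determine its kernel and image exactly. We do not treat function fields.

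Several ingredients are borrowed. Our use of Kummer theory and Chebotarev's theorem in Section 1 follows the treatment of the support problem by Corrales-Rodrig\'a\~nez and Schoof \cite{C-S} and by Khare and Prasad \cite{K-P}. Condition (\ref{Strict}) is the strictness condition of \cite{G-L} and \cite{Zha}. The construction in Section 3 is a homological variant of Deligne's. The torsor of refinements is an analogue of the torsor of theta characteristics, whose local-global behavior is studied by Poonen and Rains \cite{P-R}.

\subsection{Notation}
Algebraic groups are written in boldface, and the groups $I$ and $\Lambda$ are written additively. For a field $k$ of characteristic zero, $\Gamma_k$ is its absolute Galois group and $\mu(k)$ its group of roots of unity. We write $\Gamma_v \subset \Gamma$ for a decomposition group at $v$. At a finite place, $\OO_v$, $\varpi_v$ and $\FF_v$ are the valuation ring, a uniformizer and the residue field. For a finite set $S$ of places, $F_S = \prod_{v \in S} F_v$. A torus is {\em coflasque} if the first cohomology of its character lattice vanishes for every open subgroup of $\Gamma$.

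Let $\alg{G}(\adeles)^+$ be the set of adelic points in the closure of $\alg{G}(F)$ in $\prod_v \alg{G}(F_v)$. Weak approximation means that $\alg{G}(\adeles)^+ = \alg{G}(\adeles)$. We use the following facts; see \cite{San} and Chapter 7 of \cite{PlR}.
\begin{enumerate}
\item[(A1)]
$\alg{G}(\adeles)^+$ is an open subgroup of finite index. Simply-connected groups satisfy weak approximation.
\item[(A2)]
If a torus $\alg{T}$ splits over a Galois extension $L/F$, then $\alg{T}(\adeles)^+$ contains $\alg{T}(F_v)$ for every finite $v$ unramified in $L$.
\item[(A3)]
Every maximal $F_v$-torus of $\alg{G}$ is $\alg{G}(F_v)$-conjugate to one defined over $F$.
\end{enumerate}

The group $\alg{G}_{\sconn}$ is a product of groups $\alg{R}_{L_i/F} \alg{H}_i$, with $\alg{H}_i$ absolutely almost simple. Here is what we need to know about them.
\begin{hypothesis}
\label{Hyp}
For each $i$:
\begin{enumerate}
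\item[(a)] the metaplectic kernel of $\alg{H}_i$ over $L_i$ has order at most $\# \mu(L_i)$;
\item[(b)] every homomorphism $\alg{H}_i(L_i) \rightarrow I$ extends to a continuous character of the adelic group.
\end{enumerate}
\end{hypothesis}
Part (a) is the theorem of Prasad and Rapinchuk (Theorem 3 of \cite{PR2}; for certain unitary groups, \cite{PR1} assumes a Conjecture (U)). Part (b) follows from the Margulis--Platonov conjecture. Both parts are published theorems unless $\alg{H}_i$ is anisotropic of type ${}^2\mathsf{A}_n$, ${}^{3,6}\mathsf{D}_4$ or $\mathsf{E}_6$; see Sections 3.5 and 4.2 of \cite{PR2}. A proof of the Margulis--Platonov conjecture for all types has been announced in \cite{OAI}. The hypothesis is used only in Section 4.

\subsection{Hilbert pairings}
We have $\Lambda = \varinjlim \Hom(\mu_n, \QQ/\ZZ)$. If $k$ is a number field or a noncomplex completion of one, then $\Lambda^{\Gamma_k} = \Hom(\mu(k), \QQ/\ZZ)$.

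Let $\alg{T}, \alg{T}'$ be tori over a field $k$ of characteristic zero, with cocharacter lattices $Y, Y'$. Let $b: Y \times Y' \rightarrow \Lambda$ be a $\Gamma_k$-invariant bilinear form, killed by $n$. Since $\alg{T}[n] = Y \otimes \mu_n$, the form $b$ is a pairing $\alg{T}[n] \times \alg{T}'[n] \rightarrow \mu_n$. Write $\kappa_x \in H^1(k, \alg{T}[n])$ for the Kummer class of $x \in \alg{T}(k)$, and define
$$\{x,x'\}_b = b(\kappa_x \cup \kappa_{x'}) \in \Br(k).$$
This is independent of $n$. Transposing $b$ and exchanging $x$ with $x'$ changes its sign. Over $F_v$ we call $\beta_v^b(x,x') = \inv_v \{x,x'\}_b \in I$ the {\em Hilbert pairing} attached to $b$. It vanishes on $\alg{T}(\OO_v) \times \alg{T}'(\OO_v)$ when the tori are unramified and $v \nmid n$. If $y,y'$ are cocharacters defined over $F_v$, then
\begin{equation}
\label{Hilbert}
\beta_v^b(y(a), y'(a')) = b(y,y') \big( (a,a')_v \big),
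\end{equation}
where $(\cdot,\cdot)_v$ is the Hilbert symbol, suitably normalized. Its values generate $\mu(F_v)$. So at a finite place where both tori split, $\beta_v^b$ determines $b$.

\section{Reciprocity laws for tori}
In this section $\alg{T}$ and $\alg{T}'$ are tori over $F$, with cocharacter lattices $Y$ and $Y'$, split by a finite Galois extension $L/F$.

\begin{definition}
A {\em reciprocity law} is a continuous bimultiplicative map $\beta: \alg{T}(\adeles) \times \alg{T}'(\adeles) \rightarrow I$ which vanishes on $\alg{T}(F) \times \alg{T}'(F)$, and on $\alg{T}(F_v) \times \alg{T}'(F_w)$ for $v \neq w$.
\end{definition}
Let $\beta_v$ be the restriction of $\beta$ to $\alg{T}(F_v) \times \alg{T}'(F_v)$. Since $I$ has no small subgroups, $\beta_v$ vanishes on integral points for almost all $v$, and $\beta = \sum_v \beta_v$. If $b$ is $\Gamma$-invariant, then $\beta^b = \sum_v \beta_v^b$ is a reciprocity law, because the invariants of a class in $\Br(F)$ sum to zero.

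\begin{theorem}
\label{Reciprocity}
For every reciprocity law $\beta$ there is a unique $\Gamma$-invariant form $b: Y \times Y' \rightarrow \Lambda$ such that $\beta_v = \beta_v^b$ for almost all $v$. This equality holds at every finite $v$ unramified in $L$. It holds at every $v$ if $\alg{T}$ and $\alg{T}'$ satisfy weak approximation.
\end{theorem}

Uniqueness follows from (\ref{Hilbert}). For existence, we attach to $x \in \alg{T}(F)$ and $y' \in Y'$ the Hecke character of $L$ given by
$$\theta_{x,y'}(a) = \beta \big( x, N_{L/F}\, y'(a) \big), \quad a \in \adeles_L^\times.$$

\subsection{Bounding the order}

\begin{lemma}
Each $\theta = \theta_{x,y'}$ has finite order.
\end{lemma}
\proof
For almost all $v$ we have $x \in \alg{T}(\OO_v)$. For $t \in \alg{T}'(F_v)$, the map $\beta_v(\cdot, t)$ is a continuous character of this profinite group, so it has finite image. Hence $\theta$ takes torsion values on $L_w^\times$ for all $w$ outside a finite set $S$.

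View $\theta$ as a complex character. Waldschmidt \cite{Wal} proves that a Hecke character with algebraic values at the unramified primes is of Weil's type (A). (Finitely many exceptional primes do no harm: twist by a character of finite order which is highly ramified at them.) Thus for some $m \geq 1$ and some integers $n_\sigma$, the character $\theta^m$ is given on the identity component $L_\infty^\circ$ of $(L \otimes \RR)^\times$ by $a \mapsto \prod_{\sigma: L \rightarrow \CC} \sigma(a)^{n_\sigma}$.

Let $a \in L^\times$ be totally positive and sufficiently close to $1$ at the finite places of $S$. Since $\theta$ is trivial on $L^\times$, the number $\prod \sigma(a)^{n_\sigma}$ is a root of unity. It lies in a fixed number field, and so in a fixed finite set. These $a$ are dense in the connected group $L_\infty^\circ$. So $\theta^m$ is trivial on $L_\infty^\circ$, and therefore has finite order.
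\qed

By class field theory we may now view $\theta_{x,y'}$ as a character of $\Gamma_L$. In using Chebotarev's theorem we may restrict to primes of $L$ which are completely split over $F$, since these have density one.

\begin{lemma}
\label{Bounded}
Let $n = [L:F] \cdot \# \mu(L)$. Then $n \beta(x, \cdot) = 0$ for all $x \in \alg{T}(F)$, and $n \beta_v = 0$ for almost all $v$.
\end{lemma}
\proof
Fix a prime $\ell$, and let $\ell^e$ be the exact power of $\ell$ dividing $\# \mu(L)$. Let $\theta_\ell$ be the $\ell$-primary part of $\theta_{x,y'}$. Let $U \subset \Gamma_L$ be the proper open subgroup fixing $\mu_{\ell^{e+1}}$.

Suppose that $w \mid v$ is completely split, that $v \nmid \ell$ and $x \in \alg{T}(\OO_v)$, that $\theta_{x,y'}$ is unramified at $w$, and that the Frobenius at $w$ is not in $U$. Then the pro-$\ell$ quotient of $\alg{T}(\OO_v) \cong Y \otimes \OO_v^\times$ is killed by $\ell^e$. The value of $\theta_{x,y'}$ on the Frobenius is $\beta_v(x, y'(\varpi_v))$, so the value of $\theta_\ell$ is killed by $\ell^e$. By Chebotarev's theorem $\ell^e \theta_\ell$ vanishes on the complement of $U$, and this complement generates $\Gamma_L$.

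So $\# \mu(L)$ kills every $\theta_{x,y'}$. As $\alg{T}'(\adeles_L) = Y' \otimes \adeles_L^\times$, it kills $\beta(x,\cdot)$ on all norms, and these include all $[L:F]$-th powers. This is the first claim. The second follows by (A2).
\qed

\subsection{Kummer theory}
Fix this $n$, and let $E = L(\mu_n)$. From now on we form the characters $\theta_{x,y'}$ using $E$ in place of $L$. Each $x \in \alg{T}(F)$ gives two continuous homomorphisms
$$\kappa_x: \Gamma_E \rightarrow \alg{T}[n], \qquad \psi_x: \Gamma_E \rightarrow M = \Hom(Y', \tfrac{1}{n}\ZZ/\ZZ),$$
where $\psi_x(g)(y') = \theta_{x,y'}(g)$. Both depend additively on $x$. Both are equivariant for $\Gamma$, acting on $\Gamma_E$ by conjugation; for $\psi_x$ this holds because the norm is Galois-invariant.

\begin{proposition}
\label{Kummer}
There is a $\Gamma$-equivariant homomorphism $\phi: \alg{T}[n] \rightarrow M$ such that $\psi_x = \phi \circ \kappa_x$ for all $x \in \alg{T}(F)$.
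\end{proposition}
\proof
First, $\Ker(\kappa_x) \subset \Ker(\psi_x)$. Indeed, let $\kappa_x(g) = 0$. There are infinitely many completely split primes $w \mid v$ of $E$ whose Frobenius has the same image as $g$ under $(\kappa_x, \psi_x)$. Choose one with $n\beta_v = 0$. Then $x$ is an $n$-th power in $\alg{T}(F_v)$, so $\beta_v(x,\cdot) = 0$, and $\psi_x(g) = 0$. Consequently, whenever $\kappa_z$ is surjective, there is a unique homomorphism $\phi_z$ with $\psi_z = \phi_z \circ \kappa_z$, and it is $\Gamma$-equivariant.

Second, for every open subgroup $U \subset \Gamma_E$ there is a $z \in \alg{T}(F)$ with $\kappa_z(U) = \alg{T}[n]$. To see this, let $y_1, \ldots, y_r$ be a basis of $Y$. Choose distinct places $v_1, \ldots, v_r$, prime to $n$ and completely split in $E$, whose inertia groups lie in $U$. By (A2), choose $z$ equal to $y_j(\varpi_{v_j})$ modulo $n$-th powers in $\alg{T}(F_{v_j})$ for each $j$. Then $\kappa_z$ maps an inertia group at $v_j$ onto $y_j \otimes \mu_n$.

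Now fix $z_0$ with $\kappa_{z_0}$ surjective, and put $\phi = \phi_{z_0}$. Given $x$, let $U = \Ker(\kappa_x) \cap \Ker(\kappa_{z_0})$, and choose $z$ with $\kappa_z(U) = \alg{T}[n]$. On $U$ we have $\kappa_{xz} = \kappa_z$, and also $\psi_{xz} = \psi_z$ by the first step. So $\phi_{xz}$ is defined and equals $\phi_z$. Therefore, on all of $\Gamma_E$,
$$\psi_x = \psi_{xz} - \psi_z = \phi_z \circ \kappa_x.$$
The same argument, with $z_0$ in place of $x$ and with the same $z$, gives $\psi_{z_0} = \phi_z \circ \kappa_{z_0}$. Hence $\phi_z = \phi$.
\qed

\subsection{Proof of Theorem \ref{Reciprocity}}
Define $b$ by $b(y,y')(\zeta) = \phi(y \otimes \zeta)(y')$ for $\zeta \in \mu_n$. It is $\Gamma$-invariant. By the projection formula,
$$\beta^b \big( x, N_{E/F}\, y'(a) \big) = \sum_w \inv_w \big( \phi(\kappa_x)(y') \cup \kappa_{a_w} \big).$$
By the cohomological description of the reciprocity map, the right side is the value of the character $\phi(\kappa_x)(y')$ on the Artin symbol of $a$, up to a universal sign. Change the sign of $b$ if necessary, and subtract $\beta^b$ from $\beta$. We may then assume that $\psi_x = 0$ for all $x$, and we must prove the vanishing of $\beta_v$.

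Each $\beta(x,\cdot)$ is now a character of $\alg{T}'(\adeles) / \alg{T}'(F) N_{E/F} \alg{T}'(\adeles_E)$. This is a discrete torsion quotient of a compactly generated abelian group, so it is finite. Choose a finite set $S$ such that its characters are determined by their restrictions to $\alg{T}'(F_S)$. By continuity, $\beta(x,\cdot) = 0$ for all $x \in \alg{T}(F)$ sufficiently close to $1$ in $\alg{T}(F_S)$. By (A2), such $x$ are dense in $\alg{T}(F_v)$ for almost all $v$. So $\beta_v = 0$ for almost all $v$.

It follows that $\beta$ is continuous for the product topologies, and so it vanishes on $\alg{T}(\adeles)^+ \times \alg{T}'(\adeles)^+$. With (A2), this gives the remaining assertions.
\qed

\begin{corollary}
Let $\beta_v: F_v^\times \times F_v^\times \rightarrow I$ be continuous bimultiplicative maps, almost all vanishing on $\OO_v^\times \times \OO_v^\times$, with $\sum_v \beta_v(a,a') = 0$ for all $a,a' \in F^\times$. Then there is a character $\epsilon$ of $\mu(F)$ such that every $\beta_v$ is the composition of $\epsilon$ with the Hilbert symbol of order $\#\mu(F)$.
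\end{corollary}
Moore's theorem is the case in which each $\beta_v$ is assumed to factor through a Hilbert symbol.

\section{Levels}
In Sections 2 and 3 we assume that the derived group $\alg{H}$ of $\alg{G}$ is simply-connected. Let $\alg{D} = \alg{G}/\alg{H}$, with character lattice $X_D$ and cocharacter lattice $Y_D = Y/Y_{\sconn}$.

\subsection{Refinements}
Let $\LL(\alg{G})$ be the Galois module of all levels, and put
$$V(\alg{G}) = \Sym^2(X)^W \otimes \Lambda.$$
Since $\Sym^2(X)^W$ is a direct summand of the lattice $\Sym^2(X)$, we may view an element $Q \in V(\alg{G})$ as a quadratic form $Y \rightarrow \Lambda$. Its polarization is $B_Q(y,y') = Q(y+y') - Q(y) - Q(y')$. An integer-valued form $Q$ is invariant under the reflection $s_\alpha$ exactly when $B_Q(\alpha^\vee,y) = \langle \alpha,y \rangle Q(\alpha^\vee)$ for all $y$. So there is a homomorphism
$$\pi: V(\alg{G}) \rightarrow \LL(\alg{G}), \qquad \pi(Q) = (Q|_{Y_{\sconn}}, B_Q).$$
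We call $Q$ a {\em refinement} of $\pi(Q)$. Condition (\ref{Strict}) implies that $B$ is $W$-invariant. Hence levels and their refinements can be transported, Galois-equivariantly, to the cocharacter lattice of any maximal torus.

\begin{lemma}
\label{Refine}
The restriction $\Sym^2(X)^W \rightarrow \Sym^2(X_{\sconn})^W$ is surjective. The map $\pi$ is surjective, with kernel $\Hom(Y_D, \Lambda[2]) = X_D/2$, a subgroup of $V(\alg{D})$.
\end{lemma}
\proof
Write $Y = Y_{\sconn} \oplus Y_1$ as abelian groups. Given an integer-valued invariant form $q$ on $Y_{\sconn}$, use (\ref{Strict}) for the simple coroots to define $B$ on $Y_{\sconn} \times Y_1$. Then $Q(y + y_1) = q(y) + B(y,y_1)$ extends $q$ and is invariant under the simple reflections.

For the surjectivity of $\pi$ we may therefore assume $q = 0$. Then $B$ is a symmetric form on $Y_D$, and it is a polarization because $\Lambda$ is divisible. Finally, $\pi(Q) = 0$ means that $Q$ is additive and vanishes on $Y_{\sconn}$. In that case $2Q(y) = Q(2y) = 4Q(y)$, so $2Q = 0$. Each homomorphism $Y_D \rightarrow \Lambda[2]$ has the form $\chi^2 \otimes \frac{1}{2}$ with $\chi \in X_D$.
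\qed

The refinements of an invariant level $\lambda$ thus form a torsor under $X_D/2$. We write $\delta(\lambda) \in H^1(F, X_D/2)$ for its class.

\subsection{Even levels}

\begin{lemma}
\label{Cyclic}
Suppose that $\alg{D}$ is coflasque and $\lambda = (q,B) \in \Lev(\alg{G})$. Then every $\gamma \in \Gamma$ fixes a refinement of $\lambda$.
\end{lemma}
\proof
Let $Q$ be a refinement. We must show that $\gamma Q - Q$ lies in $(\gamma - 1)(X_D/2)$, that is, that it vanishes on $(Y_D/2)^\gamma$.

Let $C$ be the finite cyclic group through which $\gamma$ acts on $Y$. The simple coroots are a permuted basis of $Y_{\sconn}$, so $H^1(C,Y_{\sconn}) = 0$. By duality and periodicity, $H^1(C,Y_D)$ is dual to $H^1(C,X_D) = 0$. So both maps $Y^\gamma \rightarrow Y_D^\gamma \rightarrow (Y_D/2)^\gamma$ are surjective.

Let $y \in Y^\gamma$. By evenness, $2Q(y) = B(y,y) \in 2\Lambda^\gamma$. As $\gamma$ fixes $\Lambda[2]$, it follows that $Q(y) \in \Lambda^\gamma$. Hence $(\gamma Q - Q)(y) = 0$.
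\qed

\begin{proposition}
\label{LocalRefinements}
Suppose that $\alg{D}$ is coflasque, that $\alg{G}$ satisfies weak approximation, and that $\lambda \in \Lev(\alg{G})$. Then every $\Gamma_v$ fixes a refinement of $\lambda$.
\end{proposition}
\proof
Put $\delta = \delta(\lambda)$. By Lemma \ref{Cyclic}, $\delta_v = 0$ whenever $\Gamma_v$ acts on the finite set of refinements through a cyclic group. So $\delta_v = 0$ outside a finite set $S$ of finite places.

For a point $g$ of $\alg{G}$, let $\bar g$ be its image in $\alg{D}$, with Kummer class $\kappa_{\bar g}$ in the cohomology of $\alg{D}[2]$. The module $X_D/2$ is Cartier dual to $\alg{D}[2]$. By global reciprocity,
$$\sum_{v \in S} \inv_v (\delta_v \cup \kappa_{\bar g}) = 0$$
for $g \in \alg{G}(F)$. By weak approximation this holds for all $g \in \alg{G}(F_S)$. For $v \in S$, both maps $\alg{G}(F_v) \rightarrow \alg{D}(F_v) \rightarrow H^1(F_v,\alg{D}[2])$ are surjective. Indeed $H^1(F_v,\alg{H})$ is trivial by Kneser's theorem, and $H^1(F_v,\alg{D})$ is dual to $H^1(F_v,X_D) = 0$. Local duality now gives $\delta_v = 0$.
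\qed

\section{Covers attached to levels}
Deligne's construction starts with a class in $H^4(B\alg{G}, \QQ/\ZZ(1))$ over $F$. A level need not come from such a class. Besides $\delta$, there is an obstruction in $H^3(F, X_D \otimes \QQ/\ZZ)$ when $F$ has real places. We avoid both obstructions by working with homology. Recall that, since $I$ is divisible, central extensions of an abstract group $A$ by $I$ are classified by $\Hom(H_2(A,\ZZ), I)$. We call this homomorphism the {\em class} of the extension. If $x,y \in A$ commute, then its value on the Pontryagin product $x \wedge y$ is the commutator of lifts of $x$ and $y$.

\subsection{A symbol on the Schur multiplier}
Let $\alg{G}$ be defined over any field $k$ of characteristic zero. Over $\CC$, the space $B\alg{G}$ fibres over $B\alg{D}$ with $3$-connected fibre $B\alg{H}$. Its integral homology in degrees at most $4$ is therefore free and concentrated in even degrees, with $H^2 = X_D$ and $H^4 = \Sym^2(X)^W$ (see also \cite{Zha}).

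Take the derived pushforward of $\QQ/\ZZ(1)$ from the simplicial scheme $B\alg{G}$ to $\operatorname{Spec} k$, and let $K$ be its reduced part, truncated to degrees at most $4$. In the derived category of discrete $\Gamma_k$-modules there is an exact triangle
$$(X_D \otimes \QQ/\ZZ)[-2] \rightarrow K \rightarrow V(\alg{G})[-4].$$
Let $z \in H_2(\alg{G}(k),\ZZ)$. The nerve of the abstract group $\alg{G}(k)$ is a constant simplicial $k$-scheme mapping to $B\alg{G}$. Pulling back and evaluating on $z$ gives a morphism
$$z^\ast: K \rightarrow \QQ/\ZZ(1)[-2].$$
It is zero on $H^2$. Indeed, pairing with a class in $X_D \otimes \QQ/\ZZ$ is a homomorphism of finite order which factors through the divisible group $H_2(\alg{D}(\bar k),\ZZ) = \bigwedge^2 \alg{D}(\bar k)$. So $z^\ast$ factors through $V(\alg{G})[-4]$, and it does so uniquely because there are no negative Ext groups. This defines
$$c(z) \in \Ext^2_{\Gamma_k}(V(\alg{G}), \QQ/\ZZ(1)).$$
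By uniqueness, $c(z)$ is additive in $z$, and is compatible with extensions of $k$ and with homomorphisms of groups. For $Q \in V(\alg{G})^{\Gamma_k}$, define
$$\langle z, Q \rangle = c(z) \circ Q \in H^2(k, \QQ/\ZZ(1)) = \Br(k).$$
If $Q$ comes from a class in $H^4(k,K)$, then $\langle z,Q \rangle$ is the image of that class under $z^\ast$.

\begin{lemma}
\label{Symbol}
With a suitable universal choice of sign in $z^\ast$:
\begin{enumerate}
\item
If $\alg{T} \subset \alg{G}$ is a maximal torus and $x,y \in \alg{T}(k)$, then $\langle x \wedge y, Q \rangle = \{x,y\}_{B_Q}$.
\item
For every $z$ there is an element $\bar c \in \Ext^2_{\Gamma_k}(\LL(\alg{G}), \QQ/\ZZ(1))$ with $c(z) = \bar c \circ \pi$.
\end{enumerate}
\end{lemma}
\proof
For (1) we may take $\alg{G} = \alg{T}$. The class $x \wedge y$ is the image of $z_0 = (x,1) \wedge (1,y)$ under multiplication $\alg{T} \times \alg{T} \rightarrow \alg{T}$. We have
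$$V(\alg{T} \times \alg{T}) = V(\alg{T}) \oplus V(\alg{T}) \oplus (X \otimes X \otimes \Lambda),$$
and multiplication pulls $Q$ back to $(Q,Q,B_Q)$. Both projections kill $z_0$, so $c(z_0)$ vanishes on the first two summands. Hence $c(x \wedge y)$ factors through $Q \mapsto B_Q$.

Let $u \in H^2(B\alg{T}, \alg{T}[n])$ be the class of the $n$-th power isogeny. An invariant element $b$ of the third summand comes from the class $b(u_1 \cup u_2)$ on $B\alg{T} \times B\alg{T}$. The pullback of $u$ along $x: \ZZ \rightarrow \alg{T}(k)$, evaluated on the generator of $H_1(\ZZ,\ZZ)$, is $\kappa_x$ up to sign. This proves (1).

For (2), by Lemma \ref{Refine} we must show that $c(z)$ vanishes on $X_D/2 \subset V(\alg{D})$. So we may take $\alg{G} = \alg{D}$. Then $z$ is a sum of classes $x \wedge y$, and we have seen that each $c(x \wedge y)$ factors through polarization.
\qed

\subsection{Local covers}

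\begin{proposition}
\label{LocalCover}
Let $k = F_v$ and $Q \in V(\alg{G})^{\Gamma_k}$. There is a topological central extension of $\alg{G}(k)$ by a finite subgroup $\frac{1}{N}\ZZ/\ZZ \subset I$ whose class is $z \mapsto \inv_v \langle z,Q \rangle$. If $v$ is finite, we may take $N$ to divide a power of the order of $Q$.
\end{proposition}
\proof
Let $v$ be finite. Since $k$ has cohomological dimension $2$, the form $Q$ lifts to $H^4(k,K)$, one primary component at a time. The lift comes from a reduced class in $H^4(B\alg{G}, \mu_N)$, with $N$ as stated. Pulling such a class back to the nerve of $\alg{G}(k)$, and applying $H^2(k,\mu_N) = \frac{1}{N}\ZZ/\ZZ$, gives a central extension of $\alg{G}(k)$. By Deligne's construction (\cite{Del}; see \cite{Zha} for these coefficients) it is a topological extension. Its class is the required one.

If $v$ is complex, take the trivial extension. Let $v$ be real. By the comparison theorem, $K$ is computed by the singular cochains of the topological classifying space $B\alg{G}(\CC)$, with complex conjugation acting. The map from the nerve of $\alg{G}(\RR)$ factors through the topological classifying space $B\alg{G}(\RR)$, on which conjugation acts trivially. So $z^\ast$, and hence $\langle z,Q \rangle$, depends only on the image of $z$ in the finitely generated group $H_2(B\alg{G}(\RR),\ZZ)$. Extend $\inv_v \langle \cdot,Q \rangle$ to a homomorphism from this group to $\QQ/\ZZ$. It comes from a class in $H^2(B\alg{G}(\RR), \frac{1}{N}\ZZ/\ZZ)$ for some $N$, and this group classifies central extensions of Lie groups.
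\qed

\begin{lemma}
\label{Compare}
Let $v$ be finite, let $\alg{T}$ be a split maximal torus of $\alg{G}$ over $F_v$, and let $Q \in V(\alg{G})^{\Gamma_v}$ restrict to $q \in V(\alg{H})$. Consider any central extension of $\alg{G}(F_v)$ by $I$ whose restriction to $\alg{H}(F_v)$ has class $\inv_v \langle \cdot, q \rangle$. Then the commutator of $\alpha^\vee(a)$ and $y(a')$ in this extension is $\langle \alpha,y \rangle \, q(\alpha^\vee) \big( (a,a')_v \big)$.
\end{lemma}
\proof
For the extension of class $\inv_v \langle \cdot,Q \rangle$, this is Lemma \ref{Symbol}(1) and (\ref{Hilbert}). The difference of the two extensions splits over the perfect normal subgroup $\alg{H}(F_v)$. The splitting is unique, so it is invariant under conjugation by $\alg{G}(F_v)$. Hence the commutator in the difference is zero.
\qed

\subsection{Global covers}

\begin{theorem}
\label{Existence}
Let $\lambda$ be a $\Gamma$-invariant level, and suppose that each $\Gamma_v$ fixes a refinement $Q_v$ of $\lambda$. Then there is a metaplectic cover of $\alg{G}$ whose restriction to $\alg{G}(F_v)$ has class $\inv_v \langle \cdot, Q_v \rangle$ for every $v$.
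\end{theorem}
\proof
Let $\tilde G_v$ be the extension of Proposition \ref{LocalCover}, pushed out to $I$. We claim that it splits over $\alg{G}(\OO_v)$ for almost all $v$. Choose $n$ killing the finitely many refinements of $\lambda$, and choose a maximal $F$-torus $\alg{T}$. Let $v \nmid n$ be a place of good reduction for $\alg{G}$ and $\alg{T}$. The degree $N$ is prime to the residue characteristic, so the extension of $\alg{G}(\OO_v)$ is pulled back from $\alg{G}(\FF_v)$. If $\FF_v$ is large, then $\alg{H}(\FF_v)$ is perfect with trivial Schur multiplier \cite{Ste}, so the extension is pulled back from the abelian group $\alg{D}(\FF_v)$. By Lang's theorem $\alg{T}(\OO_v)$ maps onto $\alg{D}(\FF_v)$, and commutators vanish on $\alg{T}(\OO_v)$ by Lemma \ref{Symbol}(1). An abelian extension by $I$ splits, which proves the claim.

Form the restricted product of the $\tilde G_v$ along these splittings, and identify the copies of $I$. This is a central extension $\tilde G$ of $\alg{G}(\adeles)$ in which distinct places commute. It remains to show that its class vanishes on each $z \in H_2(\alg{G}(F),\ZZ)$. For all large finite $S$, the class $z$ comes from the $S$-integral points, and the value in question is $\sum_{v \in S} \inv_v \langle z,Q_v \rangle$. Apply Lemma \ref{Symbol}(2) over $F$, and put $a = \bar c \circ \lambda \in \Br(F)$. Over $F_v$ we have $\lambda = \pi(Q_v)$, so the localization of $a$ is $c(z) \circ Q_v = \langle z,Q_v \rangle$. The value is thus $\sum_v \inv_v(a) = 0$.
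\qed

\section{Classification}
We assume Hypothesis \ref{Hyp} throughout this section. Until Section \ref{General}, we continue to assume that the derived group $\alg{H}$ is simply-connected.

\subsection{Simply-connected groups}
Let $S_0$ be the finite set of finite places at which $\alg{H}$ has an anisotropic factor. For $v \notin S_0$ the group $\alg{H}(F_v)$ is perfect, and for $v \in S_0$ its commutator subgroup is open of finite index \cite{PlR}. So the continuous characters of $\alg{H}(\adeles)$ form a finite group, and they factor through $\alg{H}(F_{S_0})$. By (A1), they are determined by their restrictions to $\alg{H}(F)$.

The next proposition restates the results of \cite{PR1} and \cite{Del} in our terms.
\begin{proposition}
\label{SC}
For each metaplectic cover of $\alg{H}$ there is a unique $q \in V(\alg{H})^\Gamma$ such that its local classes are $\inv_v \langle \cdot,q \rangle$. This gives an isomorphism $\Met(\alg{H}) \cong V(\alg{H})^\Gamma$.
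\end{proposition}
\proof
The commutator between two simple factors is a character in each variable, and it vanishes on rational points, so it is zero. Hence a cover is determined by its restrictions to the factors, and $\# \Met(\alg{H}) \leq \prod_i \# \mu(L_i)$. The lattice $\Sym^2(X_{\sconn})^W$ is the permutation module on the geometric simple factors, so this bound equals $\# V(\alg{H})^\Gamma$. Theorem \ref{Existence} gives a cover for each $q$. So it suffices to prove that $q = 0$ when all its local classes vanish.

Choose a split group $\alg{G}_1$ with connected center, whose derived group is the split form of $\alg{H}$. For each simple root $\alpha$, it has a cocharacter $y$ with $\langle \alpha,y \rangle = 1$. Extend $q$ to $Q \in V(\alg{G}_1)$, and choose a finite $v$ such that $\alg{H}$ splits over $F_v$ and $\Gamma_v$ fixes $Q$. Lemma \ref{Compare}, applied to the trivial extension of $\alg{G}_1(F_v)$, gives $q(\alpha^\vee) = 0$. So $q = 0$.
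\qed

The cover corresponding to $q$ is the one called Deligne's cover in Theorem \ref{Main}.

\subsection{The level of a cover}

\begin{proposition}
\label{Level}
Let $\tilde G$ be a metaplectic cover of $\alg{G}$, and let $q$ correspond to its restriction to $\alg{H}(\adeles)$. There is a unique $B$ with $(q,B) \in \Lev(\alg{G})$, such that the commutator on $\alg{T}(F_v)$ is $\beta_v^B$ whenever $\alg{T}$ is a maximal $F$-torus which is unramified at the finite place $v$.
\end{proposition}
\proof
The commutator on $\alg{T}(\adeles)$ is a reciprocity law. Theorem \ref{Reciprocity} gives an invariant form $B_T$, which describes it at every place where $\alg{T}$ is unramified. The commutator is skew-symmetric, so $B_T$ is symmetric by uniqueness.

Extend $q$ to $Q \in V(\alg{G})$, and choose a finite $v$ such that $\alg{T}$ splits over $F_v$ and $\Gamma_v$ fixes $Q$. Comparing Lemma \ref{Compare} with (\ref{Hilbert}), we find that $(q,B_T)$ satisfies (\ref{Strict}). Two maximal $F$-tori are conjugate over any $F_v$ which splits both, and conjugation preserves commutators. So $B = B_T$ is independent of $\alg{T}$.

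It remains to prove evenness. Let $n$ kill $B$, and let $\gamma \in \Gamma$ and $y \in Y^\gamma$. Choose $v \nmid 2n$ at which $\alg{G}$ is unramified, with a Frobenius element acting as $\gamma$ on $Y$ and on $\mu_{2n}$. By (A3), choose $\alg{T}$ lying in a Borel subgroup over $F_v$. Then $\alg{T}$ is unramified at $v$, and $y$ is a cocharacter of $\alg{T}$ defined over $F_v$. An element commutes with itself, so
$$0 = \beta_v^B(y(\varpi_v), y(\varpi_v)) = B(y,y) \big( (\varpi_v,\varpi_v)_v \big) = B(y,y)(-1).$$
A character of the cyclic group $\mu(F_v)$ which kills $-1$ is twice a character. So $B(y,y) = 2a$ with $a \in \Lambda^{\Gamma_v}$. As $2na = 0$, the element $a$ is fixed by $\gamma$.
\qed

By uniqueness, the level is additive for the Baer sum. The cover constructed in Theorem \ref{Existence} has level $\lambda$, by Lemma \ref{Symbol}(1).

\subsection{Covers of level zero}

\begin{proposition}
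\label{Kernel}
There are finitely many metaplectic covers of $\alg{G}$ of level zero. If $\alg{G}$ satisfies weak approximation, there is only the trivial one.
\end{proposition}
\proof
Let $\tilde G$ have level zero, and choose a splitting $\sigma$ over $\alg{G}(F)$. By Proposition \ref{SC} there is a continuous splitting $s$ over $\alg{H}(\adeles)$. By Hypothesis \ref{Hyp}(b) we may twist $s$ so that $s = \sigma$ on $\alg{H}(F)$. This determines $s$.

The group $\alg{G}(\adeles)$ acts by conjugation on the finite set of continuous splittings over $\alg{H}(\adeles)$. Let $\eta_g$ be the character by which $g \cdot s$ differs from $s$. It is determined by its restriction to $\alg{H}(F_{S_0})$. Since distinct places commute, $\eta_g$ is a locally constant function of the component of $g$ in $\alg{G}(F_{S_0})$. For $g \in \alg{G}(F)$ it vanishes on $\alg{H}(F)$, so it is zero. Hence $\alg{G}(\adeles)^+$ fixes $s$. By (A1) there are only finitely many possibilities for the function $\eta$, and $\eta = 0$ under weak approximation.

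Suppose that $\eta = 0$. Then $s(\alg{H}(\adeles))$ is a closed normal subgroup of $\tilde G$. The quotient $\bar G$ is a central extension of the abelian group $\alg{G}(\adeles)/\alg{H}(\adeles)$. Its commutator is a continuous bimultiplicative pairing $\beta = \sum_v \beta_v$ on $\alg{G}(\adeles)$. It vanishes on $\alg{G}(F) \times \alg{G}(F)$, because $s = \sigma$ on $\alg{H}(F)$.

Let $S$ consist of the infinite places and those at which $\alg{G}$ is ramified. For $v \notin S$, choose a maximal $F$-torus $\alg{T}$ lying in a Borel subgroup over $F_v$. The torus $\alg{T} \cap \alg{H}$ is quasitrivial over $F_v$, so $\alg{G}(F_v) = \alg{H}(F_v) \alg{T}(F_v)$. By Proposition \ref{Level}, $\beta_v$ vanishes on $\alg{T}(F_v)$, and so $\beta_v = 0$. Thus $\beta$ is a pairing on $A = \alg{G}(F_S)/\alg{H}(F_S)$, and it vanishes on $\alg{G}(\adeles)^+ \times \alg{G}(\adeles)^+$. If $m$ is the index of the image of $\alg{G}(\adeles)^+$ in $A$, then $m^2 \beta = 0$. As $A/A^{m^2}$ is finite, there are only finitely many possibilities for $\beta$, and $\beta = 0$ under weak approximation.

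If $\beta = 0$ too, then $\bar G$ is a locally compact abelian group. The identity character of $I$ extends to $\bar G$, and so $\tilde G$ is trivial. Both $\eta$ and $\beta$ are additive in the pair $(\tilde G,\sigma)$, and the proposition follows.
\qed

\subsection{Reductive groups}
\label{General}
We now prove Theorem \ref{Main}. Let $\alg{G}$ be any connected reductive group, with the resolution (\ref{Resolution}). Write $Y_P$ and $Y'$ for the cocharacter lattices belonging to $\alg{P}$ and $\alg{G}'$. The levels of $\alg{G}$ are the levels $(q,B)$ of $\alg{G}'$ with $B(Y_P,Y') = 0$. Since $Y_P$ is a permutation module, $(Y')^\gamma \rightarrow Y^\gamma$ is surjective for all $\gamma$. So the two notions of evenness agree.

By Hilbert's Theorem 90 and Lang's theorem, $\alg{G}' \rightarrow \alg{G}$ is surjective on points over $F$, $F_v$ and $\adeles$. A metaplectic cover of $\alg{G}$ pulls back to one of $\alg{G}'$ in which the preimage of $\alg{P}(\adeles)$ is central. By (\ref{Hilbert}) at a split place, the level of the pullback satisfies $B(Y_P,Y') = 0$. This proves (1). The group $\Met(\alg{G})/\Lin(\alg{G})$ embeds in $\Met(\alg{G}')$ by definition, so Proposition \ref{Kernel} shows that $\lev$ has finite kernel.

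Next let $\lambda \in \Lev(\alg{G})$, and suppose that each $\Gamma_v$ fixes a refinement of $\lambda$ in $V(\alg{G}')$. Theorem \ref{Existence} gives a cover $\tilde G'$ of $\alg{G}'$ of level $\lambda$, with a splitting $\sigma$ over $\alg{G}'(F)$. By Lemma \ref{Symbol}(1), the commutator of $\alg{P}(F_v)$ with any maximal $F_v$-torus is zero. Semisimple elements are dense, so the preimage $\tilde P$ of $\alg{P}(\adeles)$ is central in $\tilde G'$. Choose a continuous character $\omega: \tilde P \rightarrow I$ which is the identity on $I$ and vanishes on the discrete subgroup $\sigma(\alg{P}(F))$. Then $\tilde G'/\Ker(\omega)$ is a central extension of $\alg{G}(\adeles)$ by $I$, and $\sigma$ descends to a splitting over $\alg{G}(F)$. This is a metaplectic cover of $\alg{G}$ of level $\lambda$.

Since $\delta$ is additive and is killed by $2$, every element of $2\Lev(\alg{G})$ has a $\Gamma$-invariant refinement. This completes the proof of (2).

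Finally, $\alg{G}'$ is birational to $\alg{G} \times \alg{P}$, and $\alg{P}$ is rational. So if $\alg{G}$ satisfies weak approximation, then so does $\alg{G}'$. In that case $\lev$ is injective by Proposition \ref{Kernel}, and it is surjective by Proposition \ref{LocalRefinements} and the construction above. This proves (3).
\qed

\subsection{Split groups}
Brylinski and Deligne attach to a central extension of $\alg{G}$ by $\alg{K}_2$ a central extension of $\alg{G}(\adeles)$ by $\mu(F)$, split over $\alg{G}(F)$ (Section 10 of \cite{B-D}). Fix a faithful character $\epsilon: \mu(F) \rightarrow \QQ/\ZZ$. Pushing out along $\epsilon$ gives a metaplectic cover, which we call a Brylinski--Deligne cover.

\begin{corollary}
\label{Split}
Let $\alg{G}$ be split, with simply-connected derived group. Then every metaplectic cover of $\alg{G}$ is isomorphic to a Brylinski--Deligne cover, and
$$\Met(\alg{G}) \cong \frac{\Sym^2(X)^W \otimes \Hom(\mu(F),\QQ/\ZZ)}{X_D/2}.$$
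For an arbitrary split group, every metaplectic cover pulls back to a Brylinski--Deligne cover of a split $z$-extension.
\end{corollary}
\proof
We may take $\alg{G}' = \alg{G}$, so that $\Met(\alg{G}) \cong \Lev(\alg{G})$. As $\Gamma$ acts trivially on $X_D/2$, it acts by translations on the refinements of an invariant level. If the level is even, then each translation has a fixed point by Lemma \ref{Cyclic}, so it is trivial. Conversely, a level with an invariant refinement $Q$ is even, since $B(y,y) = 2Q(y)$. Hence $\Lev(\alg{G}) = \pi(V(\alg{G})^\Gamma)$, which gives the formula.

Every element of $V(\alg{G})^\Gamma$ has the form $Q \otimes \epsilon$ with $Q \in \Sym^2(X)^W$. By \cite{B-D}, $Q$ is the invariant of an extension by $\alg{K}_2$, in which the commutator of $y(a)$ and $y'(a')$ is the Steinberg symbol $\{a,a'\}^{B_Q(y,y')}$. With matching normalizations, the level $(q,B)$ of the resulting cover has $B = B_Q \otimes \epsilon$. If the center of $\alg{G}$ is connected, then (\ref{Strict}) forces $q = Q|_{Y_{\sconn}} \otimes \epsilon$. The extension of $\alg{H}$ by $\alg{K}_2$ depends only on $Q|_{Y_{\sconn}}$, so comparison with the group $\alg{G}_1$ of Proposition \ref{SC} gives this formula in general. Thus the level is $\pi(Q \otimes \epsilon)$, and Brylinski--Deligne covers realize all levels.
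\qed

In particular, at a finite place prime to $\#\mu(F)$, every metaplectic cover of such a group is a pushout of one of the tame extensions studied in \cite{Wei}.

\begin{example}
Let $m = \#\mu(F)$. The multiplicative group has $m/2$ metaplectic covers, and $\alg{GL}_r$ has $m^2/2$ for $r \geq 2$. For $\alg{PGL}_2$, let $y$ generate $Y$, with $\alpha^\vee = 2y$. An invariant level is determined by $b = B(y,y) \in \ZZ/m$, with $q(\alpha^\vee) = 2b$, and it is even when $b \in 2\ZZ/m$. So $\Met/\Lin$ is cyclic of order $m/2$. The classical double cover of $\alg{SL}_2(\adeles)$ is pulled back from a metaplectic cover of $\alg{PGL}_2$ if and only if $8$ divides $m$.
\end{example}

\subsection{Two nonsplit tori}
The first example shows that one cannot replace even levels by invariant quadratic forms in Theorem \ref{Main}.

\begin{example}
\label{Quaternion}
By Witt's criterion, $\QQ(\sqrt{5},\sqrt{41})$ lies in a Galois extension $L/\QQ$ whose group is the quaternion group $\{\pm 1, \pm i, \pm j, \pm k\}$. All decomposition groups of $\QQ(\sqrt{5},\sqrt{41})$ are cyclic. So those of $L$ are proper subgroups, and hence cyclic. Let $\alg{T}$ be the torus whose cocharacter lattice $Y$ is the Hurwitz order, with $\Gal(L/\QQ)$ acting by left multiplication. The form $\operatorname{Re}(y (i+j) \bar y')$ is integer-valued, alternating and invariant. So
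$$B(y,y') = \tfrac{1}{2} \operatorname{Re}(y (i+j) \bar y') \in \tfrac{1}{2}\ZZ/\ZZ = \Lambda[2]$$
is an invariant level. Its refinements take values in $\Lambda[2]$ and factor through $Y/2$.

If $g$ has order four, then $Y$ is free over $\ZZ[g]$, so $g$ permutes a basis of $Y/2$. The refinement vanishing on this basis is fixed by $g$. Thus every $\Gamma_v$ fixes a refinement, and Theorem \ref{Existence} gives a metaplectic cover of $\alg{T}$ of level $B$.

An invariant refinement would satisfy $Q(y + gy) = B(y,gy)$ for all $y$ and $g$. Taking $y = 1$ and $g = j$ gives $Q(1+j) = \frac{1}{2}$. Taking $y = \frac{1}{2}(1+i+j+k)$ and $g = i$, so that $y(i+j)\bar y = j+k$, gives $Q(i+k) = 0$. But $1+j \equiv i+k$ modulo $2Y$. So there is no invariant refinement. A cover which comes from an extension of $\alg{T}$ by $\alg{K}_2$, or from a class in $H^4(B\alg{T},\QQ/\ZZ(1))$, has level $B_Q$ with $Q$ invariant. Our cover is therefore of neither kind.
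\end{example}

The second shows that weak approximation cannot be dropped from Theorem \ref{Main}(3).

\begin{example}
\label{NoWA}
Let $\alg{T}_0$ be the norm-one torus of $\QQ(\sqrt{-1},\sqrt{2})/\QQ$. The closure of $\alg{T}_0(\QQ)$ in $\alg{T}_0(\QQ_2)$ has index two (see \cite{San}). Let $\chi$ be the character with this kernel. On the adelic points of $\alg{T}_0 \times \alg{G}_{\mathrm{m}}$, the cocycle
$$\big( (x,a), (x',a') \big) \mapsto \val_2(a_2') \cdot \chi(x_2)$$
vanishes on rational points, and it defines a metaplectic cover. This cover is trivial away from $2$, so it has level zero. It is not abelian, so it is not linear.
\end{example}

\end{document}
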